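\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\posint}{\omega_{+}}
\newcommand{\row}{\mathsf{row}}
\newcommand{\open}{\mathsf{open}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\Cone}{\mathsf{Cone}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\Trees}{\mathsf{Trees}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}

\title{Prioritized Ordinals and the Undecidability of\\
Cost Monadic Logic over Infinite Trees}
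\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Cost monadic logic} extends monadic second-order logic with a way of
asking whether a uniform bound exists. It is decidable over finite words,
finite trees, infinite words and thin trees. Whether it is decidable over all
infinite trees, which would give a quantitative version of Rabin's theorem, has
been the central open problem of the theory of regular cost functions. We
answer this question negatively. Over infinite binary trees, boundedness is
$\Sigma^0_1$-complete and domination is $\Pi^0_2$-complete. Moreover there is a
single sentence whose boundedness on a given regular tree language is
undecidable. It follows that the two standard kinds of nondeterministic cost
automata are not equivalent on infinite trees.

The proof is based on \emph{progress measures}. We attach the counters of a
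\emph{prioritized ordinal} to the columns of a computation table. One bound,
together with the well-foundedness that a progress measure certifies, then
suffices to follow a column from row to row, which monadic second-order logic
alone cannot do.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Backgrounds}

\paragraph{Boundedness and Cost Monadic Logic}
Several hard decision problems in automata theory ask whether some quantity is
bounded uniformly over all inputs. The best known example is the star-height
problem, whose solutions by Hashiguchi~\cite{Hashiguchi88} and
Kirsten~\cite{Kirsten05} go through automata with counters. Colcombet's theory
of \emph{regular cost functions}~\cite{Colcombet09,Colcombet13} gives such
arguments a logical form. Its logic, \emph{cost monadic logic} (cost MSO), adds
to monadic second-order logic (MSO) the predicate $|Z|\le N$, which may be used
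only positively. The \emph{boundedness problem} asks whether one value of $N$
makes a given sentence true in all structures of a class. This problem and its
generalization, the \emph{domination problem}, are decidable over finite
words~\cite{Colcombet13}, finite trees~\cite{ColcombetL10} and infinite
words~\cite{KuperbergV12}.

\paragraph{The Case of Infinite Trees}
MSO is decidable over infinite trees by Rabin's theorem~\cite{Rabin69}. The
corresponding question for cost MSO has been open since the theory was
introduced. Much of the interest in it came from the work of Colcombet and
L\"oding~\cite{ColcombetL08}, who reduced the nondeterministic Mostowski index
problem to a boundedness problem over infinite trees. Decidability is known for
weak cost MSO, where quantifiers range over finite sets~\cite{VandenBoom11},
and for its quasi-weak extension~\cite{BlumensathCKPV14}.

The intended route to the full logic was a conjecture of Colcombet and L\"oding
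on finite-memory strategies in games with counters. Fijalkow, Horn, Kuperberg
and Skrzypczak~\cite{FijalkowHKS15} refuted this conjecture for general arenas.
They also proved it for arenas that arise from \emph{thin} trees (those with
countably many branches), and obtained decidability of cost MSO over thin
trees. To our knowledge these are the closest earlier results, and they leave
the case of arbitrary trees open.

On the negative side, Boja\'nczyk, Parys and Toru\'nczyk~\cite{BojanczykPT16}
proved that MSO with the unbounding quantifier of~\cite{Bojanczyk04} is
undecidable. That logic can assert both boundedness and unboundedness, and can
nest such assertions freely. The proof works already over infinite words, where
cost MSO is decidable, so it does not carry over.

\paragraph{Progress Measures}
A \emph{progress measure}~\cite{KlarlundK91,Jurdzinski00} certifies a property
of infinite paths by conditions on single steps. Hasuo, Shimizu and
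C\^{\i}rstea~\cite{HasuoSC16} detached this notion from finite parity games.
Their measures are indexed by \emph{prioritized ordinals}: tuples that have one
counter for each least fixed point and are compared by truncated lexicographic
orders. Progress at some priority spends the counter of that priority, leaves
the more significant counters alone, and may change the less significant ones
freely. In~\cite{HasuoSC16} this discipline serves verification. Here we use it
to build hard instances.

\subsection{Contributions}

\paragraph{Undecidability over Infinite Trees}
We prove that boundedness for cost MSO over infinite binary trees is
$\Sigma^0_1$-complete and that domination is $\Pi^0_2$-complete
(Thm.~\ref{thm:main}, Table~\ref{tab:status}). Both results come from one fixed
sentence $\varphi$. Its values on suitable regular sets of trees measure how
many tape cells must be inspected to see that a Turing machine halts
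(Cor.~\ref{cor:value}). The reduction is self-contained, and the matching upper
bounds use only Rabin's theorem.

\begin{table}[tbp]
\centering
\begin{tabular}{l|l}
logic and structures & boundedness and domination\\\hline\hline
cost MSO, finite words and finite trees & decidable~\cite{Colcombet13,ColcombetL10}\\\hline
cost MSO, infinite words & decidable~\cite{KuperbergV12}\\\hline
weak and quasi-weak cost MSO, infinite trees & decidable~\cite{VandenBoom11,BlumensathCKPV14}\\\hline
cost MSO, thin trees & decidable~\cite{FijalkowHKS15}\\\hline
\emph{cost MSO, infinite trees} & \emph{undecidable} (Thm.~\ref{thm:main})
\end{tabular}
\caption{Decidability of cost monadic logic}\label{tab:status}
\end{table}

\paragraph{Cost Automata Do Not Capture the Logic}
Over finite trees, decidability rests on the equivalence of two kinds of
nondeterministic automata, called $B$- and $S$-automata~\cite{ColcombetL10}. We
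show that this equivalence fails over infinite trees, and that $\varphi$ is
equivalent to no nondeterministic $S$-parity automaton
(Cor.~\ref{cor:automata}). These statements rule out all translations,
computable or not.

\paragraph{Following a Column by a Progress Measure}
To check a computation table one must compare the $j$-th letter of a row with
the $j$-th letter of the next row. MSO can quantify over \emph{selectors},
which choose one cell in each row, but it cannot say that a selector stays in
one column. As in~\cite{BojanczykPT16}, we therefore test equality of numbers
indirectly. Our test is of a different kind, however.

We give column $j$ the $j$-th counter of a prioritized ordinal, and two moves:
$b_j$ spends one unit of the counter and $a_j$ refills it. An opponent may
interrupt a selector at any time and make it take one of the two moves at its
current cell, with at most $N$ spending moves between refills. A constant
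selector survives all interruptions if the counters hold $N+1$ units. Against a
selector that keeps moving, the opponent spends when it has moved left and
refills when it has moved right. This produces a path on which some column is
spent infinitely often and never refilled, and no progress measure allows such
a path.

One difficulty remains: the logic cannot say that a tree carries a progress
measure for all its columns. We get around this by treating a failure of
well-foundedness in column $j+1$ as an error in column $j$. A second selector,
chosen before the first, marks the leftmost error in each row.

\subsection{Future Work}
Our sentence has the quantifier pattern $\exists X\,\forall Y\,\exists u$ above
its main use of the bound, and the proof needs $X$ to be chosen before $Y$. The
reduction therefore says nothing about boundedness for nondeterministic
distance-parity automata, the problem used in~\cite{ColcombetL08}. It would be
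useful to classify the quantifier patterns that remain decidable. We also do
not determine which of the two inclusions between $B$- and $S$-automata fails.

\subsection{Notations}
We write $\omega=\{0,1,2,\dotsc\}$, $\posint=\{1,2,\dotsc\}$ and
$[m,n]=\{i\in\omega\mid m\le i\le n\}$. The empty word is $\varepsilon$, and
$\inf\emptyset=\infty$. The letter $N$ denotes the bound variable of the logic,
and $n$ denotes a value for it.

\subsection{Organization of the Paper}
Cost MSO and its decision problems are recalled in \S\ref{sec:logic}. In
\S\ref{sec:boards} we introduce boards, which are the structures used in the
reduction, and their progress measures. In \S\ref{sec:robust} we define
robustness of boards, state its correctness and express it in the logic. The
undecidability results follow in \S\ref{sec:undec}. The two longer proofs are
given in full in Appendix~\ref{app:proofs}.

\section{Cost Monadic Logic over Infinite Trees}\label{sec:logic}

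\subsection{Syntax and Semantics}
A \emph{tree} over a finite alphabet $A$ is a function
$t\colon\{0,1\}^*\to A$. MSO formulas have variables for nodes and for
arbitrary sets of nodes. They can refer to membership, the two successor
relations, the prefix order and the labels. A set of trees is \emph{regular} if
an MSO sentence defines it.

\begin{definition}[cost MSO~\cite{Colcombet13,ColcombetL10}]
Formulas of \emph{cost MSO} are built like those of MSO, with additional atomic
formulas $|Z|\le N$. Here $Z$ is a set variable and $N$ is a single fixed
symbol, which is never quantified. Each such atomic formula must occur under an
even number of negations.

For a sentence $\varphi$ and $n\in\omega$, we write $t\models\varphi(n)$ if
$\varphi$ holds in $t$ when $N$ is read as $n$. The \emph{value} of $\varphi$
on $t$ is
\[
 \sem{\varphi}(t):=\inf\{n\in\omega\mid t\models\varphi(n)\}
 \;\in\;\omega\cup\{\infty\}.
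\]
\end{definition}

By positivity, $t\models\varphi(n)$ implies $t\models\varphi(n+1)$. Hence
$\sem{\varphi}(t)\le n$ if and only if $t\models\varphi(n)$.

\subsection{Decision Problems}

\begin{definition}[boundedness, limitedness, domination]
Let $f$ and $g$ be functions from trees to $\omega\cup\{\infty\}$.
\begin{itemize}
\item $f$ is \emph{bounded on} a set $L$ of trees if
 $\sup_{t\in L}f(t)<\infty$. It is \emph{bounded} if it is bounded on the set
 of all trees, and \emph{limited} if it is bounded on
 $\{t\mid f(t)<\infty\}$.
\item $f$ is \emph{dominated} by $g$, written $f\preccurlyeq g$, if for each
 $n\in\omega$ the function $f$ is bounded on $\{t\mid g(t)\le n\}$. We call $f$
 and $g$ \emph{equivalent} if each dominates the other.
\end{itemize}
These terms apply to sentences through $\sem{-}$.
\end{definition}

\begin{lemma}[upper bounds]\label{lem:upper}
For cost MSO sentences, boundedness is in $\Sigma^0_1$ and domination is in
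$\Pi^0_2$.
\end{lemma}
\begin{proof}
For a fixed $n$ the condition $|Z|\le n$ is first-order definable, so
$\varphi(n)$ is an MSO sentence. Its validity is decidable~\cite{Rabin69}. Now
$\varphi$ is bounded if and only if $\varphi(n)$ is valid for some $n$. Also
$\sem{\varphi}\preccurlyeq\sem{\psi}$ if and only if for each $n$ there is $m$
such that $\psi(n)\to\varphi(m)$ is valid.
\end{proof}

\section{Progress Measures for Boards}\label{sec:boards}

\subsection{Prelude: Computations as Tables}

\begin{definition}[rule, table, error bound]\label{def:table}
A \emph{rule} over a finite alphabet $\Theta$ is a partial function
$\delta\colon(\Theta\amalg\{\vdash\})\times\Theta\times\Theta
\rightharpoonup\Theta$. A \emph{row} is a function
$\rho\colon\posint\to\Theta$. We put $\rho(0):={\vdash}$ and, for
$j\in\posint$,
\[
 \delta(\rho,j):=\delta\bigl(\rho(j-1),\rho(j),\rho(j+1)\bigr).
\]
A \emph{table} is an infinite sequence $\rho_0,\rho_1,\dotsc$ of rows. It is
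\emph{wrong in column $j$} if, for some $k$, the letter $\delta(\rho_k,j)$ is
undefined or differs from $\rho_{k+1}(j)$.

The \emph{error bound} $\err(\rho)\in\posint\cup\{\infty\}$ of a row $\rho$ is
the infimum of those $n\in\posint$ such that every table with $\rho_0=\rho$ is
wrong in some column $j\in[1,n]$.
\end{definition}

\begin{lemma}\label{lem:machine}
There are a rule $\delta$ over an alphabet $\Theta\supseteq\{1,\square\}$ and a
computable map $e\mapsto w_e\in\Theta^*$ such that
\[
 \err(w_e1^m\square^\omega)<\infty
 \quad\Longleftrightarrow\quad
 \text{the $e$-th Turing machine halts on input $m$.}
\]
\end{lemma}
\begin{proof}
Fix a row $\rho$. The tables that start with $\rho$ form a compact space, being
a product of finite sets. Those that are not wrong in any column $j\le n$ form
a closed subset, and these subsets decrease with $n$. So $\err(\rho)=\infty$ if
and only if some table starting with $\rho$ is wrong in no column.

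Take a deterministic universal machine with one right-infinite tape. Write its
configurations as rows in the usual way, with the state attached to the scanned
letter, so that $w_e1^m\square^\omega$ is the initial configuration for program
$e$ and input $m$. Let $\delta$ compute the next configuration, and leave it
undefined where the middle letter carries the halting state. A table that
starts with an initial configuration and is wrong in no column is exactly an
infinite computation.
\end{proof}

We fix this rule $\delta$ for the rest of the paper.

\subsection{Boards and Selectors}
A board is an infinitely branching tree that carries a row at each node. Its
encoding as a binary tree is postponed to \S\ref{subsec:encoding}.

\begin{definition}[board]\label{def:board}
The set of \emph{moves} is $D:=\{a_i,b_i\mid i\in\posint\}\cup\{d\}$. The
\emph{column} of a move is given by $\col(a_i)=\col(b_i)=i$ and
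$\col(d)=\infty$. A \emph{position} is a word $v\in D^*$. A \emph{board}
assigns to each position $v$
\begin{itemize}
\item a row $\row(v)$, and
\item a set $\open(v)\subseteq\posint$.
\end{itemize}
The \emph{seeds} of a board are the rows $\row(va_i)$, for $v\in D^*$ and
$i\in\posint$.

A move is \emph{legal} at $v$ unless it is $b_i$ with $i\notin\open(v)$. A
\emph{path} from $v$ is a finite (possibly empty) or infinite sequence of
moves, each legal at the position reached so far. We write $\Cone_i(v)$ for the
set of positions reached from $v$ by finite paths all of whose moves have
column at least $i$.
\end{definition}

The move $d$ is meant to lead to the next row of a table, and each $a_i$ starts
a new table. Note that $v\in\Cone_i(v)$, and that $u\in\Cone_i(v)$ implies
$\Cone_{i+1}(u)\subseteq\Cone_i(u)\subseteq\Cone_i(v)$.

\begin{definition}[selector, cost, divergence]\label{def:selector}
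A \emph{selector} is a function $Y\colon D^*\to\posint$. A legal move $m$ at
$v$ is called
\begin{itemize}
\item \emph{$Y$-free} if $\col(m)>Y(v)$,
\item a \emph{$Y$-reset} if $m=a_{Y(v)}$, and
\item a \emph{$Y$-increment} if $m=b_{Y(v)}$.
\end{itemize}
A \emph{$Y$-path} is a path all of whose moves are of these three kinds. The
\emph{cost} of a finite $Y$-path is the largest number of $Y$-increments in a
segment that contains no $Y$-reset.

We say that $Y$ \emph{diverges at} $u$ if there is an infinite $Y$-path from
$u$ with no $Y$-reset and infinitely many $Y$-increments. We say that
\emph{column $i$ diverges at $u$} if the constant selector $i$ does. The
selector $v\mapsto Y(v)+1$ is denoted by $Y+1$.
\end{definition}

Explicitly, column $i$ diverges at $u$ if some infinite path from $u$ uses only
$b_i$ and moves of column greater than $i$, and uses $b_i$ infinitely often. In
this case column $i$ diverges at every position on that path.

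\subsection{Progress Measures}
The following is a simple variant of the notions in~\cite{HasuoSC16}. We need
infinitely many counters, so we let the earlier ones be the more significant;
the convention in~\cite{HasuoSC16} is the opposite.

\begin{definition}[prioritized ordinal, progress measure]\label{def:pm}
A \emph{prioritized ordinal} is a sequence $\alpha=(\alpha_1,\alpha_2,\dotsc)$
of ordinals. We write $\alpha\preceq_i\beta$ (resp.\ $\alpha\prec_i\beta$) if
$(\alpha_1,\dotsc,\alpha_i)$ is lexicographically at most (resp.\ smaller than)
$(\beta_1,\dotsc,\beta_i)$.

A \emph{progress measure} for a board assigns a prioritized ordinal $p(v)$ to
each position $v$. For each $i\in\posint$ and each legal move $m$ at $v$ we
require:
\begin{enumerate}
\item \textbf{(Invariance)} if $\col(m)>i$ then $p(vm)\preceq_i p(v)$;
\item \textbf{(Progress)} if $m=b_i$ then $p(vm)\prec_i p(v)$.
\end{enumerate}
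\end{definition}

\begin{lemma}\label{lem:pm}
If a board has a progress measure, then no column diverges at any position.
\end{lemma}
\begin{proof}
Along a path that witnesses the divergence of column $i$, the first $i$ entries
of $p$ never increase lexicographically, and they decrease infinitely often.
This is impossible because $i$-tuples of ordinals are well-ordered.
\end{proof}

If $a_i$ is given priority $2i$ and $b_i$ priority $2i+1$, then the conclusion
of the lemma is a min-parity condition with infinitely many priorities, as
studied in~\cite{GraedelW06}. The next boards have just enough room in each
counter.

\begin{definition}[canonical board]\label{def:canonical}
Let $n\in\omega$ and let $T=(\rho_k)_{k\in\omega}$ be a table. Define $p$ by
$p(\varepsilon):=(n+1,n+1,\dotsc)$ and, writing $p(v)=(\alpha_1,\alpha_2,\dotsc)$,
\begin{align*}
 p(vd)&:=p(v),\\
 p(va_i)&:=(\alpha_1,\dotsc,\alpha_{i-1},\;n+1,\;n+1,n+1,\dotsc),\\
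 p(vb_i)&:=(\alpha_1,\dotsc,\alpha_{i-1},\;\max(\alpha_i-1,0),\;n+1,n+1,\dotsc).
\end{align*}
The \emph{canonical board} $C(n,T)$ is given by
\[
 \open(v):=\{i\mid p(v)_i>0\}
 \quad\text{and}\quad
 \row(v):=\rho_k,
\]
where $d^k$ is the longest suffix of $v$ that belongs to $d^*$.
\end{definition}

A move of column greater than $i$ leaves the first $i$ entries of $p$
unchanged. A legal move $b_i$ decreases the $i$-th entry and leaves the earlier
ones unchanged. So $p$ is a progress measure for $C(n,T)$. Every seed of
$C(n,T)$ is $\rho_0$.

\begin{example}
Let $n=1$. The moves $b_2,b_3,b_2$ lead through the prioritized ordinals
\[
 (2,2,2,\dotsc),\quad(2,1,2,\dotsc),\quad(2,1,1,2,\dotsc),\quad(2,0,2,\dotsc).
\]
At the last of these positions $b_2$ is illegal. No move of column greater than
$2$ changes this. Any of $a_2$, $a_1$ and $b_1$ makes $b_2$ legal again.
\end{example}

\section{Robust Boards}\label{sec:robust}

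\subsection{Robustness and Its Correctness}
In the next two definitions, $X$ points to an alleged error in each row, and
$Y$ is the column that the board puts forward in its defense.

\begin{definition}[safe position]\label{def:safe}
Let $X$ and $Y$ be selectors on a board. A position $u$ is \emph{$(X,Y)$-safe}
if the following hold.
\begin{enumerate}
\item\label{c:open} \textbf{(Openness)} $Y(u)\in\open(u)$.
\item\label{c:order} \textbf{(Order)} $Y(u)\le X(u)$.
\item\label{c:contact} \textbf{(Contact)} Some finite path of $Y$-free moves
 leads from $u$ to a position $u'$ with $X(u')=Y(u')$.
\item\label{c:comp} \textbf{(Computation)} The letter
 $\delta\bigl(\row(u),Y(u)\bigr)$ is defined and equals
 $\row(ud)\bigl(Y(ud)\bigr)$.
\item\label{c:next} \textbf{(Next column)} The selector $Y+1$ does not diverge
 at $u$.
\end{enumerate}
\end{definition}

\begin{definition}[$n$-robust board]\label{def:robust}
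Let $n\in\omega$. A board is \emph{$n$-robust} if:
\begin{enumerate}
\item[(a)] column $1$ diverges at no position; and
\item[(b)] for each selector $X$ with values in $[1,n]$, there are a selector
 $Y$ and a position $v$ such that every position reached from $v$ by a $Y$-path
 of cost at most $n$ is $(X,Y)$-safe.
\end{enumerate}
\end{definition}

Nothing in these definitions compares column numbers that belong to different
rows. In particular, Cond.~\ref{c:comp} does not require $Y(u)=Y(ud)$.
Nevertheless robustness detects exactly how many columns of a table can be
correct. This is our main technical result.

\begin{theorem}[correctness of robustness]\label{thm:correct}
Let $n\in\omega$.
\begin{enumerate}
\item \textbf{(Soundness)} Every $n$-robust board has a seed $\rho$ with
 $\err(\rho)>n$.
\item \textbf{(Completeness)} If $\err(\rho)>n$, then there is a board that is
 $n$-robust, is not $(n+1)$-robust, and has $\rho$ as its only seed.
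\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:correct}. Completeness is witnessed by a
canonical board and constant selectors $Y$. Soundness must deal with arbitrary
boards, which need not have a progress measure, and with arbitrary $Y$.

\begin{remark}[the role of the bound]
The restriction on cost in (b) cannot be dropped. Without it an opponent
exhausts the first counter of a canonical board, and completeness fails. Nor
does our argument allow a constant in place of $n$: in the soundness proof a
selector may move left $n-1$ times in succession, and each such step is
answered by an increment. On the other hand, the number of resets is
unrestricted, so the canonical board must offer its moves forever. Its encoding
is neither finite nor thin, in line with the positive results in
Table~\ref{tab:status}.
\end{remark}

\subsection{Robustness in Cost Monadic Logic}\label{subsec:encoding}
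We encode moves by the prefix code
\[
 \code{a_i}:=0^i10,\qquad \code{b_i}:=0^i11,\qquad \code{d}:=1,
\]
and positions by concatenation. The node $\code{v}0^i$, for $i\in\posint$, is
called the \emph{cell} $(v,i)$. Let $A:=\Theta\times\{0,1\}$.

\begin{definition}[the board of a tree]
The \emph{board of} a tree $t$ over $A$ is read off from its cells. If the cell
$(v,i)$ has the label $(\theta,o)$, then $\row(v)(i)=\theta$, and
$i\in\open(v)$ if and only if $o=1$. All other labels are ignored.
\end{definition}

Distinct pairs $(v,i)$ give distinct cells, so every board is the board of some
tree.

\begin{proposition}\label{prop:sentence}
There is a cost MSO sentence $\varphi$ over $A$ such that, for each tree $t$
and each $n\in\omega$, we have $t\models\varphi(n)$ if and only if the board of
$t$ is not $n$-robust.
\end{proposition}

The sentence is written out in Appendix~\ref{app:sentence}. For a set $R$ of
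rows, let $\Trees(R)$ be the set of trees whose boards have all their seeds in
$R$.

\begin{corollary}[the values of $\varphi$]\label{cor:value}
For each nonempty set $R$ of rows,
\[
 \sup_{t\in\Trees(R)}\sem{\varphi}(t)\;=\;\sup_{\rho\in R}\err(\rho).
\]
Moreover, if $\err(\rho)=\infty$ then $\sem{\varphi}$ takes every value in
$\posint$ on $\Trees(\{\rho\})$.
\end{corollary}
\begin{proof}
Suppose that the right-hand side is a finite number $n$. By
Thm.~\ref{thm:correct}.1, no tree in $\Trees(R)$ has an $n$-robust board. So
$\sem{\varphi}\le n$ on $\Trees(R)$. Conversely, let $\rho\in R$ and
$n<\err(\rho)$. Thm.~\ref{thm:correct}.2 gives a tree $t\in\Trees(\{\rho\})$ in
which $\varphi(n)$ fails and $\varphi(n+1)$ holds, that is,
$\sem{\varphi}(t)=n+1$.
\end{proof}

\section{Undecidability}\label{sec:undec}

\subsection{Boundedness and Domination}

\begin{theorem}[undecidability of cost MSO over infinite trees]\label{thm:main}
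\leavevmode
\begin{enumerate}
\item It is undecidable whether the fixed sentence $\varphi$ is bounded on a
 given regular set of trees.
\item Boundedness of cost MSO sentences is $\Sigma^0_1$-complete, already over
 the one-letter alphabet. Limitedness is undecidable.
\item Domination between cost MSO sentences is $\Pi^0_2$-complete, already when
 the dominated sentence is $\varphi$.
\end{enumerate}
\end{theorem}
\begin{proof}
The upper bounds are Lem.~\ref{lem:upper}. The set of nodes $\code{va_i}$ is a
regular set of words, hence MSO-definable. Each row is written along a single
branch. So MSO can say that all seeds belong to a given $\omega$-regular set of
rows.

For item~1, let $L_e:=\Trees(\{w_e\square^\omega\})$. An MSO sentence
$\sigma_e$ that defines $L_e$ can be computed from $e$. By Cor.~\ref{cor:value}
and Lem.~\ref{lem:machine}, $\varphi$ is bounded on $L_e$ if and only if the
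$e$-th machine halts on input $0$.

For item~2, the sentence $\neg\sigma_e\lor\varphi$ has value $0$ outside $L_e$
and agrees with $\varphi$ on $L_e$. If the machine halts on $0$, this sentence
is bounded, hence limited. Otherwise it takes arbitrarily large finite values
by Cor.~\ref{cor:value}, so it is neither limited nor bounded. To pass to the
one-letter alphabet, represent the labels by set variables and quantify them
universally. The value of the resulting sentence on the unlabeled tree is the
supremum of $\sem{\neg\sigma_e\lor\varphi}$ over all trees over $A$.

For item~3, let $\psi_e$ be a cost MSO sentence which says that each seed
belongs to $w_e1^*\square^\omega$, and has at most $N$ cells with the letter
$1$ after its first $|w_e|$ cells. Then
\[
 \{t\mid\sem{\psi_e}(t)\le n\}
 =\Trees\bigl(\{w_e1^m\square^\omega\mid m\le n\}\bigr).
\]
By Cor.~\ref{cor:value} and Lem.~\ref{lem:machine}, $\varphi$ is bounded on this
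set if and only if the $e$-th machine halts on all inputs $m\le n$. So
$\sem{\varphi}\preccurlyeq\sem{\psi_e}$ if and only if the machine halts on all
inputs. The latter property is $\Pi^0_2$-complete.
\end{proof}

\subsection{Consequences for Cost Automata}
Nondeterministic \emph{$B$-parity} and \emph{$S$-parity automata} are parity
tree automata with counters. The value of a $B$-automaton on a tree is the
infimum, over accepting runs, of the supremum of the counter values. The value
of an $S$-automaton is the supremum, over accepting runs, of the infimum of the
checked counter values. Let $\mathbf{B}$ and $\mathbf{S}$ be the classes of
functions that are equivalent to the value of such an automaton.

We use only the following known facts, for which see~\cite{VandenBoom12}. They
are not needed elsewhere in the paper.
\begin{enumerate}
\item[(F1)] Given a nondeterministic $S$-parity automaton $\mathcal{S}$ and a
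 nondeterministic $B$-parity automaton $\mathcal{B}$, it is decidable whether
 $\sem{\mathcal{S}}\preccurlyeq\sem{\mathcal{B}}$.
\item[(F2)] $\mathbf{B}$ contains the values of MSO formulas and of
 $|Z|\le N$. It is closed under minimum, maximum and inf-projection, which
 interpret $\lor$, $\land$ and $\exists$. The class $\mathbf{S}$ is closed
 under sup-projection, which interprets $\forall$.
\end{enumerate}

\begin{corollary}\label{cor:automata}
Over infinite trees, $\sem{\varphi}\notin\mathbf{S}$ and
$\mathbf{B}\neq\mathbf{S}$.
\end{corollary}
\begin{proof}
Suppose that $\sem{\varphi}$ is equivalent to $\sem{\mathcal{S}}$ for some
$S$-parity automaton $\mathcal{S}$. From an MSO sentence defining a set $L$ we
can compute a parity automaton $\mathcal{B}$ for $L$. Viewed as a $B$-automaton
without counters, it has value $0$ on $L$ and $\infty$ elsewhere. Then
$\varphi$ is bounded on $L$ if and only if
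$\sem{\mathcal{S}}\preccurlyeq\sem{\mathcal{B}}$. By (F1) this is decidable,
contradicting Thm.~\ref{thm:main}.1.

If $\mathbf{B}=\mathbf{S}$, then (F2) and induction on negation normal forms
put the value of every cost MSO formula in $\mathbf{S}$. This contradicts the
first claim.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app:proofs}

\subsection{Proof of Thm.~\ref{thm:correct}}\label{app:correct}

\begin{proof}
\textbf{Item 1 (soundness).}
The case $n=0$ is trivial, since error bounds are positive. Let $n\ge1$.
Assume, towards a contradiction, that a board is $n$-robust and that each of
its seeds $\rho$ has $\err(\rho)\le n$.

\medskip\noindent\emph{Step 1: marking the leftmost error.}
For a position $u$, consider the table
\[
 \Tab(u):=\bigl(\row(u\,a_{n+1}\,d^k)\bigr)_{k\in\omega}.
\]
It starts with a seed, so it is wrong in some column in $[1,n]$. Hence we can
define a selector with values in $[1,n]$ by
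\begin{equation}\label{eq:X}
 X(u):=\min\bigl\{\,j\in[1,n]\;\big|\;
 \Tab(u)\text{ is wrong in column }j,\text{ or column }j+1
 \text{ diverges at }u\,\bigr\}.
\end{equation}
Let $Y$ and $v$ be given for this $X$ by Def.~\ref{def:robust}(b). Call a
position \emph{covered} if it is reached from $v$ by a $Y$-path of cost at most
$n$. Every covered position $u$ is $(X,Y)$-safe, and in particular
$Y(u)\le X(u)\le n$. A $Y$-free move from a covered position leads to a covered
position.

\medskip\noindent\emph{Step 2: $Y$ never settles in a column.}
We claim:
\begin{quote}
$(*)$ For each covered $u$ and each $r\in\posint$, there is
$z\in\Cone_{r+1}(u)$ with $Y(z)\neq r$.
\end{quote}
Suppose instead that $Y$ is constantly $r$ on $K:=\Cone_{r+1}(u)$. Then
$r=Y(u)\le n$. At a position of $K$, a legal move is $Y$-free if and only if
its column is at least $r+1$. So $K$ is exactly the set of positions reached
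from $u$ by $Y$-free moves, and all its elements are covered. By
Cond.~\ref{c:contact} at $u$, there is $u'\in K$ with $X(u')=Y(u')=r$.
By~\eqref{eq:X} there are two cases.
\begin{itemize}
\item $\Tab(u')$ is wrong in column $r$. Then for some $z=u'a_{n+1}d^k$ the
 letter $\delta(\row(z),r)$ is undefined or differs from $\row(zd)(r)$. The
 moves $a_{n+1}$ and $d$ are always legal and have column greater than $r$. So
 $z$ and $zd$ belong to $K$, and $Y(z)=Y(zd)=r$. This contradicts
 Cond.~\ref{c:comp} at $z$.
\item Column $r+1$ diverges at $u'$. A path that witnesses this uses only moves
 of column at least $r+1$. It therefore stays in $K$, where $Y+1$ is constantly
 $r+1$. So the same path shows that $Y+1$ diverges at $u'$. This contradicts
 Cond.~\ref{c:next} at $u'$.
\end{itemize}
This proves $(*)$.

\medskip\noindent\emph{Step 3: an infinite sequence of interruptions.}
We construct positions $u_0,z_0,u_1,z_1,\dotsc$, in this order along one
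infinite $Y$-path $\pi$ from $v$, and numbers $r_0,r_1,\dotsc$. We maintain the
invariant that $r_0,\dotsc,r_k\in[1,n]$ and that the part of $\pi$ up to $u_k$
has cost at most $n$. Put $u_0:=v$ and $r_0:=Y(v)$.

Assume that $u_k$ and $r_k$ are given. By $(*)$ we can choose a shortest
position $z_k\in\Cone_{r_k+1}(u_k)$ with $Y(z_k)\neq r_k$; possibly $z_k=u_k$.
On the path from $u_k$ to $z_k$, the selector $Y$ has the value $r_k$ at every
position before $z_k$. So all moves of this path are $Y$-free, and $z_k$ is
covered. We put
\[
 r_{k+1}:=Y(z_k),\qquad
 u_{k+1}:=
 \begin{cases}
  z_k\,a_{r_{k+1}}&\text{if }r_{k+1}>r_k,\\
  z_k\,b_{r_{k+1}}&\text{if }r_{k+1}<r_k.
 \end{cases}
\]
Since $z_k$ is covered, we have $r_{k+1}\in[1,n]$. By Cond.~\ref{c:open} at
$z_k$ the new move is legal. It is a $Y$-reset in the first case and a
$Y$-increment in the second.

It remains to bound the cost. The only moves that are not $Y$-free are those
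from $z_l$ to $u_{l+1}$. If these are $Y$-increments for all $l$ with
$l_0\le l\le l_1$, where $l_1\le k$, then
\[
 n\ge r_{l_0}>r_{l_0+1}>\dotsb>r_{l_1+1}\ge1.
\]
So there are at most $n-1$ of them, and the invariant is preserved.

\medskip\noindent\emph{Step 4: a diverging column.}
Let $i$ be the least number that occurs infinitely often among the $r_k$.
Choose $k_0$ such that $r_k\ge i$ for all $k\ge k_0$. For $k\ge k_0$ we observe
the following.
\begin{itemize}
\item Each move between $u_k$ and $z_k$ has column greater than $r_k\ge i$.
\item If $r_{k+1}>i$, then the move from $z_k$ to $u_{k+1}$ has column greater
 than $i$.
\item If $r_{k+1}=i$, then $r_k>i$, because $r_k\ge i$ and $r_k\neq r_{k+1}$.
 So the move from $z_k$ to $u_{k+1}$ is $b_i$.
\end{itemize}
The last case occurs infinitely often. Hence column $i$ diverges at every
position of $\pi$ from $u_{k_0}$ on. By Def.~\ref{def:robust}(a) we have
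$i\ge2$, so $i-1\in[1,n]$.

Now take $k\ge k_0$ with $r_{k+1}=i$. Column $i$ diverges at $z_k$,
so~\eqref{eq:X} gives
\[
 X(z_k)\le i-1<i=Y(z_k).
\]
This contradicts Cond.~\ref{c:order} at the covered position $z_k$, and proves
item~1.

\bigskip\noindent\textbf{Item 2 (completeness).}
Since $\err(\rho)>n$, there is a table $T=(\rho_k)_{k\in\omega}$ with
$\rho_0=\rho$ that is wrong in no column in $[1,n]$. Consider the canonical
board $C(n,T)$ with its progress measure $p$ (Def.~\ref{def:canonical}). Its
only seed is $\rho$.

\medskip\noindent\emph{The board is $n$-robust.}
By Lem.~\ref{lem:pm} no column diverges anywhere, so (a) holds. For (b), let
$X$ be a selector with values in $[1,n]$. (If $n=0$ there is none.) Let $j$ be
the largest number for which there is a position $v_0$ such that
\begin{equation}\label{eq:cone}
 X\ge j\quad\text{on }\Cone_j(v_0).
\end{equation}
The number $1$ has this property, and any number that has it is at most $n$. So
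$j\in[1,n]$ exists. Fix a corresponding $v_0$. Put $v:=v_0a_j$, and let $Y$ be
the constant selector $j$.

Let $u$ be reached from $v$ by a $Y$-path of cost at most $n$. All moves of
this path have column at least $j$, so $u\in\Cone_j(v_0)$. We check the
conditions of Def.~\ref{def:safe} at $u$.
\begin{enumerate}
\item We have $p(v)_j=n+1$. A $Y$-free move leaves the $j$-th entry of $p$
 unchanged, a $Y$-reset sets it to $n+1$, and a $Y$-increment decreases it by
 one. The cost is at most $n$, so $p(u)_j\ge1$. Thus $j\in\open(u)$.
\item $Y(u)=j\le X(u)$ holds by~\eqref{eq:cone}.
\item By the maximality of $j$, there is $u'\in\Cone_{j+1}(u)$ with
 $X(u')\le j$. As $\Cone_{j+1}(u)\subseteq\Cone_j(v_0)$, we get $X(u')=j$
 from~\eqref{eq:cone}. The path from $u$ to $u'$ consists of $Y$-free moves.
\item For some $k$ we have $\row(u)=\rho_k$ and $\row(ud)=\rho_{k+1}$. The
 table $T$ is not wrong in column $j$, because $j\le n$.
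\item $Y+1$ is the constant selector $j+1$. It does not diverge, by
 Lem.~\ref{lem:pm}.
\end{enumerate}

\noindent\emph{The board is not $(n+1)$-robust.}
Let $X$ be the constant selector $1$. Suppose that $Y$ and $v$ satisfy (b) for
the bound $n+1$, and put $c:=p(v)_1\le n+1$. We show by induction on $l\le c$
that $vb_1^l$ is reached from $v$ by a $Y$-path of cost $l$. This is clear for
$l=0$. If it holds for some $l<c$, then $vb_1^l$ is $(X,Y)$-safe. So
$Y(vb_1^l)=1$ by Cond.~\ref{c:order}, and $b_1$ is legal there by
Cond.~\ref{c:open}. Thus $b_1$ is a further $Y$-increment.

Hence $vb_1^c$ is $(X,Y)$-safe, and Cond.~\ref{c:open}--\ref{c:order} give
$1\in\open(vb_1^c)$. This contradicts $p(vb_1^c)_1=0$.
\end{proof}

\subsection{Proof of Prop.~\ref{prop:sentence}}\label{app:sentence}

\begin{proof}
We identify a position $v$ with the node $\code{v}$, and first list the notions
that are definable in plain MSO.
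\begin{itemize}
\item \emph{Positions and cells.} The positions form the regular set
 $(1+0^+10+0^+11)^*$, which we define by a formula $\mathsf{pos}(v)$. The cells
 of a position $v$ are the nodes in $v0^+$. Within one row, the order of
 columns is the prefix order, and the next cell is the $0$-successor.
\item \emph{Moves.} From $v$, the move $d$ leads to $v1$. The two moves at a
 cell $c\in v0^+$ lead to $c10$ and $c11$. Legality of the latter is read from
 the label of $c$.
\item \emph{Selectors.} A selector is represented by a set of cells that
 contains exactly one cell of each position; call this property
 $\mathsf{sel}(Y)$. The selector $Y+1$ is the set $\{c0\mid c\in Y\}$. The
 constant selector $1$ is the set of all nodes $v0$ such that $v$ is a
 position. Whether a move is $Y$-free, a $Y$-reset or a $Y$-increment is
 determined by comparing cells of a single row.
\item \emph{Paths.} A finite path is determined by its two endpoints. So there
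 is a formula $\mathsf{path}(Y,v,u)$ saying that the position $u$ is reached
 from $v$ by a $Y$-path. An infinite path is represented by the set of nodes on
 a branch, so divergence of a selector at a position is definable too.
\end{itemize}
Cond.~\ref{c:comp} of Def.~\ref{def:safe} reads three adjacent cells of the row
of $u$ and one cell of the row of $ud$. All four are located by $Y$, and
$\delta$ is finite. So this condition is definable, and the other four are
definable by the list above. We obtain an MSO formula $\mathsf{safe}(X,Y,u)$.
We also obtain an MSO sentence $\mathsf{div}_1$ saying that column $1$ diverges
at some position.

The bound is used in two formulas. Each has the form
$\forall Z\,(\chi\to|Z|\le N)$ with $\chi$ in MSO, so the bound occurs
positively.
\begin{itemize}
\item $\mathsf{small}(X)$ says the following. If $Z$ is a set of cells of one
 position, all of them at or before the cell chosen by $X$, then $|Z|\le N$.
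 This holds if and only if $X$ has its values in $[1,N]$.
\item $\mathsf{cheap}(Y,v,u)$ says the following. If $Z$ is a set of positions
 at which the path from $v$ to $u$ takes a $Y$-increment, and the path takes no
 $Y$-reset between any two of them, then $|Z|\le N$. For a $Y$-path this holds
 if and only if the cost is at most $N$.
\end{itemize}
Finally we put
\begin{align*}
 \varphi\;:=\;\mathsf{div}_1\;\lor\;\exists X\,\Bigl(\,
 &\mathsf{sel}(X)\land\mathsf{small}(X)\land
 \forall Y\,\forall v\,\Bigl(\mathsf{sel}(Y)\land\mathsf{pos}(v)\;\to\\
 &\qquad\exists u\,\bigl(\mathsf{path}(Y,v,u)\land\mathsf{cheap}(Y,v,u)
 \land\neg\,\mathsf{safe}(X,Y,u)\bigr)\Bigr)\Bigr).
\end{align*}
Both $\mathsf{small}$ and $\mathsf{cheap}$ occur positively, so $\varphi$ is a
sentence of cost MSO. When $N$ is read as $n$, its two disjuncts are the
negations of (a) and (b) in Def.~\ref{def:robust}.
\end{proof}

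\end{document}
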